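\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Sh}{Sh}

\title{The sharp threshold for embeddability of random simplicial complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

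\begin{abstract}
A sparse random graph, bipartite or not, stops being planar when its cycle rank becomes linear. We show that this principle holds in every dimension. Wagner proved that the threshold for the Linial--Meshulam complex $Y_d(n,p)$ to embed in $\R^{2d}$ has order $1/n$. We prove that for every $d\geq 2$ the threshold is sharp, and that it equals the Linial--Peled threshold $c_d/n$ for the appearance of top homology. Above the threshold, the least number of faces whose deletion restores embeddability is asymptotic to the top Betti number.

The results extend to random multipartite complexes, the higher-dimensional analogues of random bipartite graphs. Along the way we show that the asymptotic Betti numbers of $Y_d(n,c/n)$ do not depend on the coefficient field, and that there is no torsion below the threshold.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation}

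Planarity of sparse random graphs is governed by the cycle rank. The graph $G(n,c/n)$ is planar with high probability (\emph{whp}) if $c<1$. If $c>1$ its cycle rank is linear in $n$, and Dowden, Kang and Krivelevich \cite{DKK} showed that its genus is asymptotically half the cycle rank. Do, Erde and Kang found the same picture in the random bipartite graph $G(n_1,n_2,p)$.

\begin{theorem}[\cite{DEK}, Theorems 1.3 and 1.4]\label{t:DEK}
Let $1\ll n_1=\lambda n_2$ and $p=c/\sqrt{n_1n_2}$, where $\lambda\le 1$ and $c$ are constants. If $c<1$, then whp $G(n_1,n_2,p)$ is planar. If $c>1$, then whp its genus is $(\gamma+o(1))pn_1n_2$ for an explicit $\gamma=\gamma(c,\lambda)$.
\end{theorem}

Here too the genus is asymptotically half the cycle rank. The reason is the same in both models: there are few short cycles, so every embedding has few faces, and Euler's formula does the rest.

In dimension $d$ the counterpart of planarity is embeddability in $\R^{2d}$, since every $d$-dimensional complex embeds in $\R^{2d+1}$. The counterpart of the cycle rank is the top Betti number $\beta=\dim H_d$. The counterpart of $G(n,p)$ is the \emph{Linial--Meshulam complex} $Y_d(n,p)$ \cite{LM,MW}, which has $n$ vertices and a complete $(d-1)$-skeleton, and contains each $d$-face independently with probability $p$. Wagner determined the order of its threshold for embeddability.

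\begin{theorem}[\cite{Wagner}]\label{t:Wagner}
For every $d$ there are constants $0<a_d<A_d$ such that whp $Y_d(n,c/n)$ embeds in $\R^{2d}$ if $c<a_d$, and does not if $c>A_d$.
\end{theorem}

For piecewise linear (PL) embeddings, Adiprasito's proof of the Gr\"unbaum--Kalai--Sarkaria conjecture \cite{Adi} gives non-embeddability for $c>(d+1)(d+2)$. In the other direction, arguments that collapse away the $d$-faces cannot pass the collapsibility threshold, which is $(1+o(1))\log d$ for large $d$ \cite{AL,ALLM}. Linear embeddings of random complexes were studied by Newman and Pavelka \cite{NP}. To the best of our knowledge, the location of a sharp threshold was not known for any $d\ge2$.

The behaviour of the real Betti number, on the other hand, is known precisely. Let $t_d$ be the root in $(0,1)$ of $(d+1)(1-t)+(1+dt)\log t=0$, and put
\[
c_d=\frac{-\log t_d}{(1-t_d)^d}.
\]
Then $c_2\approx2.754$, $c_3\approx3.907$, and $c_d=d+1-o(1)$ for large $d$.

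\begin{theorem}[Linial and Peled \cite{LP}]\label{t:LP}
Let $d\geq2$ and $Y=Y_d(n,c/n)$. If $c<c_d$, then whp $\beta(Y;\R)=o(n^d)$. If $c>c_d$, then whp $\beta(Y;\R)=(1+o(1))b_d(c)\binom nd$, where
\[
b_d(c)=ct(1-t)^d+\frac{c}{d+1}(1-t)^{d+1}-(1-t)>0
\]
and $t$ is the smallest positive root of $t=e^{-c(1-t)^d}$.
\end{theorem}

We show that this transition in homology is also the transition in embeddability.

\subsection{Main results}
Throughout, $d\geq2$ is fixed, and embeddings are topological unless stated otherwise. We begin below the threshold.

\begin{theorem}\label{main1}
If $c<c_d$, then whp $Y_d(n,c/n)$ embeds in $\R^{2d}$. For $d\geq3$ the embedding can be chosen PL.
\end{theorem}

Above the threshold we measure how far the complex is from being embeddable. The \emph{skewness} $\sk(K)$ is the least number of $d$-faces whose deletion from $K$ leaves a complex that embeds in $\R^{2d}$.

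\begin{theorem}\label{main2}
If $c>c_d$, then whp $Y=Y_d(n,c/n)$ does not embed in $\R^{2d}$. Moreover, whp
\[
\sk(Y)=(1+o(1))\,b_d(c)\binom nd .
\]
\end{theorem}

So, to first order, the cheapest way to make $Y$ embeddable is to destroy all of its top homology.

The analogue of $G(n_1,n_2,p)$ is the \emph{random multipartite complex} $Y(n_0,\dots,n_d;p)$. Its vertices are split into classes of sizes $n_0,\dots,n_d$, and each $d$-simplex with one vertex in every class is present independently with probability $p$.

\begin{theorem}\label{main3}
For all $\lambda_0,\dots,\lambda_d>0$ there is a constant $c^*\in(0,\infty)$ such that the following holds for $Y=Y(\lfloor\lambda_0n\rfloor,\dots,\lfloor\lambda_dn\rfloor;c/n)$.
\begin{enumerate}
\item If $c<c^*$, then whp $Y$ embeds in $\R^{2d}$.
\item If $c>c^*$, then there is a constant $b>0$ such that whp both $\sk(Y)$ and $\beta(Y;\R)$ are $(1+o(1))bn^d$.
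\end{enumerate}
If $\lambda_0=\dots=\lambda_d=1$, then $c^*=c_d$ and $b=(d+1)b_d(c)$.
\end{theorem}

The proof of Theorem \ref{t:LP} is spectral and is specific to real coefficients, whereas embeddability depends on torsion as well. We therefore need the following result.

\begin{theorem}\label{main4}
Let $c>0$ and $Y=Y_d(n,c/n)$. Then whp $\beta(Y;\F)=\beta(Y;\R)+o(n^d)$ for all fields $\F$ simultaneously. If $c<c_d$, then whp $H_{d-1}(Y;\Z)$ is torsion-free.
\end{theorem}

The second statement is the subcritical case, for constant $c$, of a conjecture of \L uczak and Peled \cite{LuP}.

\subsection{Techniques and outline of the paper}
In the subcritical regime we replace the non-zero entries of the boundary matrix, one row at a time, by indeterminates, and show that the rank hardly changes. The final rank is a matching number, which does not depend on the field. This step adapts the pinning technique of \cite{Mon}, as used for sparse random matrices in \cite{ACGM,CEGHR}; the new point is to pin whole vertex stars. A thinning argument of the kind used in \cite{LP} then removes all cohomology that does not come from boundaries of $(d+1)$-simplices. The embedding is provided by the van Kampen--Shapiro--Wu theorem for $d\geq3$, and by an argument of Kranjc \cite{Kranjc}, based on Freedman's work, for $d=2$.

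The supercritical regime needs a new idea. Euler's formula is not available. Wagner's method uses homological minors, which are assembled from chains on disjoint vertex sets, but just above $c_d$ the complex induced on half of the vertices is subcritical. Our substitute for Euler's formula is the following counting theorem.

\begin{theorem}\label{t:count}
Let $C,\epsilon>0$. If $n$ is large enough, then for every $m$ there are fewer than
\[
e^{-Cn^d}\binom{n}{d+1}^m\Big/m!
\]
sets $K$ of $m$ $d$-faces on $[n]$ such that $K$ embeds in $\R^{2d}$, every vertex lies in at most $Cn^{d-1}$ faces of $K$, and $\beta(K;\F_2)\geq\epsilon n^d$.
\end{theorem}

The proof is a dimension count. Such a complex has $\Theta(n^{2d})$ pairs of faces, but only $O(n^{2d-1})$ intersecting pairs. This forces many linear relations between products of cycles. We use them to write the obstruction of a small non-embeddable complex, which is \emph{not} contained in $K$, as a sum of obstructions of complexes that do embed. That is a contradiction.

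Section \ref{s:pre} collects notation and known results. Section \ref{s:sub} treats the subcritical regime and Section \ref{s:super} the supercritical regime. Section \ref{s:dis} lists some open problems.

\section{Preliminaries}\label{s:pre}

\subsection*{Notation}
A \emph{face} is a $(d+1)$-subset of $[n]$, a \emph{ridge} is a $d$-subset, and $\cT$ is the set of all faces. We identify a complex with its set of faces $K\subseteq\cT$. Lower-dimensional simplices will not matter: our embeddings include the complete $(d-1)$-skeleton, while our obstructions apply to the union of the faces alone.

For a field $\F$ we write $C(K;\F)$ for the space of $d$-chains and $Z(K;\F)$ for the space of $d$-cycles. We put $\beta(K;\F)=\dim Z(K;\F)$, and $\rk_\F(K)=|K|-\beta(K;\F)$ is the rank of the boundary matrix. The \emph{shadow} $\Sh_\F(K)$ is the set of $\sigma\in\cT$ with $\partial\sigma\in\partial C(K;\F)$.

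The group $H^d(K;\Z)$ is generated by the indicator cochains $\sigma^*$ of the faces, and deleting $\sigma$ from $K$ replaces it by its quotient by $\sigma^*$. We have $Z(K;\F)=\operatorname{Hom}(H^d(K;\Z),\F)$. By Hadamard's inequality,
\begin{equation}\label{e:had}
\text{the torsion subgroup of $H^d(K;\Z)$ has order at most $(d+1)^{|K|/2}$.}
\end{equation}

Let $\nu(K)$ be the size of a largest matching in the incidence graph between the faces of $K$ and the ridges, and let $\df(K)=|K|-\nu(K)$. A non-zero minor gives a matching, so $\rk_\F(K)\le\nu(K)$, that is, $\beta(K;\F)\geq\df(K)$. If the non-zero entries of the boundary matrix are replaced by distinct indeterminates, its rank becomes exactly $\nu(K)$.

A \emph{dense host} is a sequence $\cH=\cH_n\subseteq\cT$ with $|\cH|=\Omega(n^{d+1})$, and $\cH_p$ contains each face of $\cH$ independently with probability $p$. Both of our models are of this form. Logarithms are natural, and implicit constants may depend on all fixed parameters.

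\subsection*{The van Kampen obstruction}
For $x,y\in C(\cT;\F_2)$ let $x\wedge y=x\otimes y+y\otimes x$. This is a symmetric $\cT\times\cT$ matrix with zero diagonal. For a subspace $V$, let $V\wedge V$ be the span of all $x\wedge y$ with $x,y\in V$. Given such a matrix $w$, let $\pi(w)$ be its restriction to the pairs of faces that share a vertex. Fix $n$ points in general position in $\R^{2d}$, and let
\[
\chi(w)=\sum w_{\sigma\tau}\in\F_2,
\]
where the sum is over the unordered pairs of disjoint faces whose convex hulls meet.

A \emph{Flores complex} $F$ consists of the $3^{d+1}$ transversals of $d+1$ disjoint triples of vertices; for $d=1$ it is $K_{3,3}$. An \emph{octahedron} is defined in the same way from $d+1$ disjoint pairs. We identify an octahedron with the sum of its faces, which is a cycle over $\F_2$. For $\sigma\in F$, the faces of $F$ disjoint from $\sigma$ form an octahedron $O_\sigma$. Put $w_F=\sum_{\sigma\in F}\sigma\otimes O_\sigma$, so that $\pi(w_F)=0$.

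\begin{theorem}[van Kampen \cite{vK}; see also \cite{FKT}]\label{t:vK}\
\begin{enumerate}
\item If $K$ embeds in $\R^{2d}$, then $\chi(w)=0$ for every $w\in Z(K;\F_2)\wedge Z(K;\F_2)$ with $\pi(w)=0$.
\item $\chi(w_F)=1$ for every Flores complex $F$.
\end{enumerate}
\end{theorem}

In the usual language, a matrix $w$ as in (1) is a symmetric cycle of the \emph{deleted product}, the subcomplex of $K\times K$ formed by products of disjoint simplices. The value $\chi(w)$ is its pairing with the mod $2$ van Kampen class.

For the converse, let $\vartheta$ be the integer cochain on the deleted product that records the signed crossing numbers of a general position map $K\to\R^{2d}$. Let $\iota$ be the involution on cochains induced by exchanging the factors, with the sign chosen so that $\iota\vartheta=\vartheta$.

\begin{theorem}[\cite{vK,Shapiro,Wu}; see also \cite{FKT}]\label{t:SW}
If $d\geq3$ and $\vartheta=\delta(\psi+\iota\psi)$ for some integer cochain $\psi$, then $K$ has a PL embedding in $\R^{2d}$.
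\end{theorem}

\subsection*{Further tools}
We use Chernoff's bound, Pinsker's inequality, basic properties of entropy, and the next four results.

\begin{theorem}[Freedman \cite{Freedman}]\label{t:Fr}
Every integral homology $3$-sphere bounds a compact contractible topological $4$-manifold. Every closed topological $4$-manifold homotopy equivalent to $S^4$ is homeomorphic to $S^4$.
\end{theorem}

\begin{theorem}[\cite{ALLM}, Theorem 4.1]\label{t:ALLM}
For every $c>0$ there is $\delta>0$ such that whp the following holds in $Y_d(n,c/n)$. Every non-empty set of at most $\delta n^d$ faces that covers no ridge exactly once contains the boundary of a $(d+1)$-simplex.
\end{theorem}

\begin{theorem}[\cite{ES}]\label{t:ES}
For every $\delta>0$ there is $\delta'>0$ such that, for large $n$, every set of at least $\delta|\cT|$ faces contains at least $\delta'n^{3d+3}$ Flores complexes.
\end{theorem}

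\begin{theorem}[\cite{BLS}]\label{t:BLS}
If a sequence of finite graphs has a local weak limit, then the ratio of the matching number to the number of vertices converges to a constant that depends only on this limit.
\end{theorem}

\section{Subcritical regime: proof of Theorems \ref{main1} and \ref{main4}}\label{s:sub}

\subsection{Changing the field}
The first two lemmas hold on both sides of the threshold. Let $\cH$ be a dense host, let $\sigma_1,\sigma_2,\dots$ be independent uniformly random faces of $\cH$, and let $Y_m=\{\sigma_1,\dots,\sigma_m\}$.

\begin{lemma}\label{l:rank}
If $m=O(n^d)$, then $\E[\nu(Y_m)-\rk_\F(Y_m)]=O(n^{d-1/2})$, uniformly over all fields $\F$.
\end{lemma}

\begin{proof}
Let $a_j=\partial\sigma_j$, viewed as a vector indexed by ridges. Let $a'_j$ be a vector with the same support whose non-zero entries are new indeterminates. We work over the resulting extension of $\F$. The vectors $a_j$ have rank $\rk_\F(Y_m)$, and the vectors $a_j'$ have rank at least $\nu(Y_m)$.

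For a vertex $v$, let $S_v$ be the span of the unit vectors $e_\rho$ with $v\in\rho$. Put $T=\lceil\sqrt n\rceil$. Independently of everything else, choose uniformly random vertices $v_1,\dots,v_T$ and a uniformly random $\theta\in\{0,\dots,T-1\}$. Let $P_i=S_{v_1}+\dots+S_{v_i}$, so that $\dim P_\theta=O(n^{d-1/2})$.

Fix a subspace $R$. Call a ridge $\rho$ \emph{frozen} if $e_\rho\in R+P_\theta$. Call a face $\sigma$ \emph{ambiguous} if $R+P_\theta$ contains a vector that is supported on the ridges of $\sigma$ and is non-zero on an unfrozen ridge $\rho=\sigma\setminus\{v\}$. In that case $e_\rho\in R+P_\theta+S_v$, since all the other ridges of $\sigma$ contain $v$.

Let $f_i$ be the number of ridges with $e_\rho\in R+P_i$. Counting the pairs $(\rho,v)$ above shows that the expected number of ambiguous faces is at most
\[
n\,\E[f_{\theta+1}-f_\theta]=\frac nT\,\E[f_T-f_0]\le\frac nT\binom nd .
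\]
If $\sigma$ is not ambiguous, then a vector whose support is exactly the set of ridges of $\sigma$ lies in $R+P_\theta$ if and only if all these ridges are frozen. This condition does not depend on the entries of the vector.

Now take $R=\operatorname{span}(a'_1,\dots,a'_{j-1},a_{j+1},\dots,a_m)$, which is independent of $\sigma_j$. Adding $a_j$ or adding $a_j'$ to $R+P_\theta$ gives the same dimension unless $\sigma_j$ is ambiguous, and this has probability $O(1/T)$. Summing over $j$, the expected ranks of the two families differ by at most $O(m/T)+O(n^{d-1/2})=O(n^{d-1/2})$.
\end{proof}

Next we find one large subcomplex that has no cycles over any field.

\begin{lemma}\label{l:basis}
Let $\cH$ be a dense host, $p=O(1/n)$ and $Y=\cH_p$. Then whp there is $K\subseteq Y$ with $H^d(K;\Z)=0$ and $|Y\setminus K|\le\df(Y)+o(n^d)$. In particular, whp $\beta(Y;\F)=\df(Y)+o(n^d)$ for all fields $\F$ simultaneously.
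\end{lemma}

\begin{proof}
We may generate $Y$ as $Y_m$, where $m$ is an independent Poisson variable with mean $-|\cH|\log(1-p)$. So we may fix $m=O(n^d)$. Let $B_\F$ be the set of $t\le m$ with $\sigma_t\notin\Sh_\F(Y_{t-1})$. The corresponding faces have independent boundaries over $\F$, and $|B_\F|=\rk_\F(Y)$.

Fix a prime $q$, and split $[m]$ into $O(n^{1/4})$ intervals of length at most $L=\lceil n^{d-1/4}\rceil$. Consider $t\in B_{\F_q}\setminus B_\Q$ in an interval $(t_0,t_1]$. There are two cases.

Suppose first that $\sigma_t\in\Sh_\Q(Y_{t_0})$. Adding all such faces to $Y_{t_0}$ does not change the rank over $\Q$, while each of them raises the rank over $\F_q$. The rank over $\F_q$ never exceeds the rank over $\Q$. Hence the interval contains at most $\rk_\Q(Y_{t_0})-\rk_{\F_q}(Y_{t_0})$ such $t$. By Lemma \ref{l:rank} this has expectation $O(n^{d-1/2})$.

Otherwise $\sigma_t\in\Sh_\Q(Y_{t-1})\setminus\Sh_\Q(Y_{t_0})$. Let $s_t=\PP(\sigma_{t+1}\in\Sh_\Q(Y_t))$, which is non-decreasing in $t$. The expected number of such $t$ in the interval is at most $L(s_{t_1}-s_{t_0})$, and these bounds sum to at most $L$.

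Thus $\E|B_{\F_q}\setminus B_\Q|=O(n^{d-1/4})$. By Lemma \ref{l:rank}, also $\E|B_\Q\setminus B_{\F_q}|=O(n^{d-1/4})$. Let $K'$ consist of the faces whose indices lie in $B_\Q$ and in $B_{\F_q}$ for every prime $q\le n^{1/8}$. By Markov's inequality and Lemma \ref{l:rank}, whp $|K'|\geq\nu(Y)-o(n^d)$.

The group $H^d(K';\Z)$ is finite and its order has no prime factor $q\le n^{1/8}$. As long as the group is non-trivial, we can delete a face $\sigma$ whose class $\sigma^*$ is non-zero, and this divides the order by more than $n^{1/8}$. By \eqref{e:had}, after $O(n^d/\log n)$ deletions we reach the required $K$. The last assertion follows from $\df(Y)\le\beta(Y;\F)\le|Y\setminus K|$.
\end{proof}

\subsection{Constructing the embedding}
Boundaries of $(d+1)$-simplices occur in $Y_d(n,c/n)$ with probability bounded away from zero, so we have to allow for them.

\begin{definition}
A complex $K$ is \emph{almost acyclic} if there are vertex-disjoint $(d+1)$-simplices $\Delta_1,\dots,\Delta_r$, with $r\geq0$, whose boundaries lie in $K$ and span $Z(K;\F)$ for every field $\F$.
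\end{definition}

\begin{lemma}\label{l:thin}
Let $\cH$ be a dense host and $p=O(1/n)$. Suppose that whp $\df(\cH_p)=o(n^d)$. Then for every constant $\alpha\in(0,1)$, whp $\cH_{\alpha p}$ is almost acyclic.
\end{lemma}

\begin{proof}
Let $Y'=\cH_p$, and let $\partial\Delta_1,\dots,\partial\Delta_r$ be the boundaries of $(d+1)$-simplices in $Y'$. A first moment calculation shows that whp they are vertex-disjoint and $r\le\log n$. Whp we also have $|Y'|=O(n^d)$, the conclusion of Theorem \ref{t:ALLM}, and, by Lemma \ref{l:basis}, $\beta(Y';\F)=o(n^d)$ uniformly in $\F$. Fix such a $Y'$.

Call a cycle of $Y'$ \emph{large} if it is not in the span of the $\partial\Delta_i$. Subtracting multiples of the $\partial\Delta_i$ from a large cycle gives a non-zero cycle that misses a face of each $\partial\Delta_i$. By Theorem \ref{t:ALLM}, a large cycle therefore has at least $\delta n^d/2$ faces in its support.

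Fix a field $\F$ and a subcomplex of $Y'$, and retain each of its faces independently with probability $\sqrt\alpha$. We claim that with probability $1-e^{-\Omega(n^d)}$ no large cycle over $\F$ survives. To see this, repeatedly choose a large cycle that avoids the faces known to be deleted, and reveal the status of a new face in its support. Each deletion found in this way lowers the Betti number, so at most $o(n^d)$ are found. If a large cycle survives, then the process runs for at least $\delta n^d/2$ steps. The claim follows from Chernoff's bound.

We obtain $\cH_{\alpha p}$ from $Y'$ by two such rounds. Whp the result $Y''$ of the first round has no large cycle over $\Q$. By \eqref{e:had}, only $O(n^d)$ primes divide the order of the torsion subgroup of $H^d(Y'';\Z)$. For any other prime $q$ we have $\beta(Y'';\F_q)=\beta(Y'';\Q)$, so $Y''$ has no large cycle over $\F_q$. By the claim and a union bound, whp the second round removes all large cycles over the $O(n^d)$ exceptional prime fields. The same then holds over every field. Finally, as the $\Delta_i$ are disjoint, a surviving combination of the $\partial\Delta_i$ involves only those that survive entirely.
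\end{proof}

\begin{lemma}\label{l:embed}
An almost acyclic complex $K$, together with the complete $(d-1)$-skeleton, embeds in $\R^{2d}$. For $d\geq3$ the embedding can be chosen PL.
\end{lemma}

\begin{proof}
Let $X$ be obtained from $K$ and the skeleton by filling in the simplices $\Delta_i$. It collapses to a $d$-dimensional complex $K^-$, in which one face of each $\Delta_i$ is missing. Since $K^-$ has no cycles over any field, $H^d(X;\Z)=H^d(K^-;\Z)=0$.

Choose disjoint closed caps on the unit sphere of $\R^{2d}$, one for each $\Delta_i$. As $d+2\le2d$, we can place the vertices of $\Delta_i$ affinely independently on the boundary of its cap. Place all other vertices on the sphere outside the caps, and perturb the points generically. Each $\Delta_i$ is then a face of the convex hull. So under the induced linear map $X\to\R^{2d}$, the only singularities are transverse double points of two disjoint faces, neither of which lies in any $\Delta_i$.

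Let $d\geq3$. If $\sigma$ and $\tau$ cross, then $\sigma^*$ is a cocycle on $X$, and so $\sigma^*=\delta\phi$ for some integer cochain $\phi$. Hence $\sigma^*\times\tau^*=\delta(\phi\times\tau^*)$ on $K\times K$, and this remains true on the deleted product. The cochain $\vartheta$ is an integer combination of the cochains $\sigma^*\times\tau^*+\iota(\sigma^*\times\tau^*)$ over crossing pairs. So Theorem \ref{t:SW} applies.

Let $d=2$. We follow the method of Kranjc \cite{Kranjc}. The boundary of a small ball around a double point meets the two sheets in a Hopf link. Replace each such ball by a punctured $\pm\mathbb{CP}^2$, in which this link bounds disjoint discs. This embeds $X$ in an orientable PL $4$-manifold. Let $W$ be a regular neighbourhood of $X$ there. It is also a regular neighbourhood of $K^-$, so it has a handle decomposition with handles of index at most $2$. In particular $\pi_1(\partial W)\to\pi_1(W)$ is onto.

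Since $H^2(W;\Z)=0$, the group $H_2(W;\Z)$ vanishes and $H_1(W;\Z)$ is free. Attach $2$-handles along curves in $\partial W$ that represent a basis of $H_1(W;\Z)$. The result $W'$ is acyclic, so $\partial W'$ is a homology $3$-sphere, and $\pi_1(\partial W')\to\pi_1(W')$ is again onto. By Theorem \ref{t:Fr} we can glue a contractible manifold to $W'$ along $\partial W'$. This gives a simply connected homology $4$-sphere, which is homeomorphic to $S^4$. As $X$ is a proper subset of it, $X$ embeds in $\R^4$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main4}]
The first part of Theorem \ref{main4} is contained in Lemma \ref{l:basis}. Now let $c<c'<c_d$. By Theorem \ref{t:LP}, whp $\df(Y_d(n,c'/n))=o(n^d)$. By Lemma \ref{l:thin}, whp $Y=Y_d(n,c/n)$ is almost acyclic, and then it embeds by Lemma \ref{l:embed}. Moreover, the boundary matrix of an almost acyclic complex has the same rank over every field, so $H_{d-1}(Y;\Z)$ is torsion-free.
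\end{proof}

\section{Supercritical regime}\label{s:super}

Until Section \ref{s:final}, all coefficients are in $\F_2$ and are omitted from the notation.

\subsection{Relations between products of cycles}\label{s:det}
This subsection is deterministic. Write $\langle x,y\rangle=\pi(x\wedge y)$. This is a symmetric bilinear map with $\langle x,x\rangle=0$. When an argument is a subspace, the same notation denotes the span of all the values.

Fix a complex $K_0$ and a linear map $\ell\colon\partial C(K_0)\to C(K_0)$ with $\partial\ell=\mathrm{id}$. Define
\[
z_\sigma=\sigma+\ell(\partial\sigma)\quad\text{if }\sigma\in\Sh(K_0),\qquad z_\sigma=0\quad\text{otherwise}.
\]
Then $z_\sigma\in Z(K_0\cup\{\sigma\})$. By linearity of $\ell$, every octahedron $O\subseteq\Sh(K_0)$ satisfies
\begin{equation}\label{e:lin}
\sum_{\sigma\in O}z_\sigma=O.
\end{equation}
Let $\tau_1,\tau_2,\dots$ be a sequence of faces, and put
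\[
K_s=K_0\cup\{\tau_1,\dots,\tau_s\},\qquad V_s=\operatorname{span}(z_{\tau_1},\dots,z_{\tau_s}),\qquad M_s=\langle V_s,V_s\rangle .
\]
Note that $V_s\subseteq Z(K_s)$ and $M_{s+1}=M_s+\langle z_{\tau_{s+1}},V_s\rangle$. For an octahedron $O\subseteq\Sh(K_0)$, let
\[
U_s(O)=M_s+\sum_{\sigma'\in O}\langle z_{\sigma'},V_s\rangle+\langle C(K_0),O\rangle .
\]

\begin{definition}
At time $s$, we say that
\begin{itemize}
\item a pair of faces $(\sigma,\sigma')$ is \emph{forbidden} if $K_s\cup\{\sigma,\sigma'\}$ does not embed in $\R^{2d}$;
\item a pair $(\sigma,\sigma')$ is \emph{free} if $\langle z_\sigma,z_{\sigma'}\rangle\notin M_s+\langle z_\sigma,V_s\rangle+\langle z_{\sigma'},V_s\rangle$;
\item a face $\sigma$ \emph{hits} $O$ if $\langle z_\sigma,V_s\rangle\cap U_s(O)\not\subseteq M_s$.
\end{itemize}
\end{definition}

The key observation is that every Flores complex in the shadow exhibits one of these three events.

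\begin{lemma}\label{l:flores}
Let $F\subseteq\Sh(K_0)$ be a Flores complex. At every time $s$, either some pair of disjoint faces of $F$ is forbidden or free, or some $\sigma\in F$ hits $O_\sigma$.
\end{lemma}

\begin{proof}
Suppose not. Let $\{\sigma,\sigma'\}$ be a pair of disjoint faces of $F$. As it is not free, there are $y_{\sigma\sigma'},y_{\sigma'\sigma}\in V_s$ and $x_{\{\sigma,\sigma'\}}\in V_s\wedge V_s$ such that
\[
w_{\{\sigma,\sigma'\}}:=z_\sigma\wedge z_{\sigma'}+z_\sigma\wedge y_{\sigma\sigma'}+z_{\sigma'}\wedge y_{\sigma'\sigma}+x_{\{\sigma,\sigma'\}}
\]
lies in $\ker\pi$. All the cycles involved lie in $K_s\cup\{\sigma,\sigma'\}$, which embeds. So $\chi(w_{\{\sigma,\sigma'\}})=0$ by Theorem \ref{t:vK}(1).

Fix $\sigma$ and let $y_\sigma=\sum_{\sigma'\in O_\sigma}y_{\sigma\sigma'}$. Summing the equations $\pi(w_{\{\sigma,\sigma'\}})=0$ over $\sigma'\in O_\sigma$ and using \eqref{e:lin}, we get
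\[
\langle z_\sigma,y_\sigma\rangle\in\langle z_\sigma,O_\sigma\rangle+\sum_{\sigma'\in O_\sigma}\langle z_{\sigma'},V_s\rangle+M_s .
\]
Since $\sigma$ is disjoint from every face of $O_\sigma$, we have $\langle z_\sigma,O_\sigma\rangle=\langle\ell(\partial\sigma),O_\sigma\rangle\in\langle C(K_0),O_\sigma\rangle$. Hence $\langle z_\sigma,y_\sigma\rangle\in U_s(O_\sigma)$. As $\sigma$ does not hit $O_\sigma$, it follows that $\langle z_\sigma,y_\sigma\rangle\in M_s$. So there is $x_\sigma\in V_s\wedge V_s$ such that
\[
w_\sigma:=z_\sigma\wedge y_\sigma+x_\sigma
\]
lies in $\ker\pi$. Since $K_s\cup\{\sigma\}$ embeds, $\chi(w_\sigma)=0$.

Now $\sigma'\in O_\sigma$ if and only if $\sigma\in O_{\sigma'}$. Applying \eqref{e:lin} once in each factor gives
\[
\sum_{\{\sigma,\sigma'\}}z_\sigma\wedge z_{\sigma'}=\sum_{\sigma\in F}\sum_{\sigma'\in O_\sigma}z_\sigma\otimes z_{\sigma'}=\sum_{\sigma\in F}\sum_{\sigma'\in O_\sigma}z_\sigma\otimes\sigma'=\sum_{\sigma'\in F}O_{\sigma'}\otimes\sigma'=w_F,
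\]
where the first sum is over unordered disjoint pairs. Therefore
\[
x:=w_F+\sum_{\{\sigma,\sigma'\}}w_{\{\sigma,\sigma'\}}+\sum_{\sigma\in F}w_\sigma
\]
lies in $V_s\wedge V_s$. It also lies in $\ker\pi$, and $K_s$ embeds, so $\chi(x)=0$. Hence $\chi(w_F)=0$, contradicting Theorem \ref{t:vK}(2).
\end{proof}

The next lemma bounds the number of hits in terms of the number of free pairs.

\begin{lemma}\label{l:hits}
Suppose that every vertex lies in at most $D$ faces of $K_0$, and let $O\subseteq\Sh(K_0)$ be an octahedron. Then for every $k$,
\[
\sum_{s<k}\mathbf 1[\tau_{s+1}\text{ hits $O$ at time }s]\le(2d+2)D+\sum_{s<k}\sum_{\sigma'\in O}\mathbf 1[(\tau_{s+1},\sigma')\text{ is free at time }s].
\]
\end{lemma}

\begin{proof}
Write $U_s=U_s(O)$ and $u_s=\dim U_s-\dim M_s\geq0$. Only faces that meet a vertex of $O$ contribute to $\langle C(K_0),O\rangle$, so $u_0\le(2d+2)D$.

The space $U_{s+1}$ is spanned by $U_s+M_{s+1}$ and the vectors $\langle z_{\tau_{s+1}},z_{\sigma'}\rangle$ with $\sigma'\in O$. Such a vector already lies in $U_s+M_{s+1}$ unless the pair $(\tau_{s+1},\sigma')$ is free. Moreover,
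\[
\dim(U_s+M_{s+1})-\dim M_{s+1}=\dim U_s-\dim(U_s\cap M_{s+1}),
\]
and $U_s\cap M_{s+1}$ contains $M_s$, strictly so if $\tau_{s+1}$ hits $O$. Therefore
\[
u_{s+1}\le u_s-\mathbf 1[\tau_{s+1}\text{ hits }O]+\sum_{\sigma'\in O}\mathbf 1[(\tau_{s+1},\sigma')\text{ is free}].
\]
Summing over $s<k$ proves the lemma.
\end{proof}

\subsection{Counting embeddable complexes: proof of Theorem \ref{t:count}}
Suppose that the theorem fails for infinitely many $n$, and consider only those $n$. Choose one of the complexes $K$ in question uniformly at random, and list its faces in a uniformly random order $\sigma_1,\dots,\sigma_m$. This sequence is exchangeable, $\epsilon n^d\le m\le Cn^d$, and its entropy satisfies
\begin{equation}\label{e:ent}
H(\sigma_1,\dots,\sigma_m)\geq m\log|\cT|-Cn^d .
\end{equation}
We will find a stretch of the sequence that looks locally independent, and in which a positive proportion of the faces lie in the shadow of the earlier ones. We then show that forbidden pairs, free pairs and hits are all rare there.

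\medskip\noindent\emph{Step 1: choosing the stretch.}
For $0\le t<m$ let
\[
r_t=\PP\bigl(\sigma_{t+1}\in\Sh(\{\sigma_1,\dots,\sigma_t\})\bigr),\qquad D_t=\log|\cT|-H(\sigma_{t+1}\mid\sigma_1,\dots,\sigma_t).
\]
Both sequences are non-negative and, by exchangeability, non-decreasing. We have $\sum_tr_t=\E\beta(K)\geq\epsilon n^d$, and $\sum_tD_t\le Cn^d$ by \eqref{e:ent}. Put $\gamma=\epsilon/(4C)$. It follows that
\[
r_t\geq2\gamma\quad\text{and}\quad D_t\le1/\gamma\qquad\text{whenever}\quad m-\epsilon n^d/2\le t\le m-\epsilon n^d/4 .
\]
Let $k=\lceil n^{d-1/4}\rceil$. By the pigeonhole principle we can fix $t$ such that $t$ and $t+k$ lie in this range and $D_{t+k}-D_t=O(k/n^d)=o(1)$.

We apply the definitions of Section \ref{s:det} with $K_0=\{\sigma_1,\dots,\sigma_t\}$ and $\tau_s=\sigma_{t+s}$, choosing $\ell$ as a function of $K_0$. Let $\mu$ be the conditional law of $\tau_1$ given $\sigma_1,\dots,\sigma_t$. This is a random probability measure on $\cT$.

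For $s<k$, consider the conditional law of $(\tau_{s+1},\tau_{s+2})$ given $\sigma_1,\dots,\sigma_{t+s}$. By exchangeability, its expected relative entropy with respect to $\mu\otimes\mu$ equals
\[
(D_{t+s}-D_t)+(D_{t+s+1}-D_t)=o(1).
\]
(This is the standard correlation rounding argument; see \cite{Mon,RT}.) By Pinsker's inequality, for every function $g\colon\cT^2\to[0,1]$ determined by $\sigma_1,\dots,\sigma_{t+s}$,
\begin{equation}\label{e:tv}
\E\,g(\tau_{s+1},\tau_{s+2})=\E\int g\,d(\mu\otimes\mu)+o(1),
\end{equation}
uniformly in $g$ and $s<k$.

\medskip\noindent\emph{Step 2: forbidden pairs and free pairs are rare.}
Let $A_s$ and $B_s$ be the $\mu\otimes\mu$-measures of the sets of forbidden pairs and of free pairs at time $s$. Since $K$ embeds, the pair $(\tau_{s+1},\tau_{s+2})$ is never forbidden. So by \eqref{e:tv},
\begin{equation}\label{e:A}
\sum_{s<k}\E A_s=o(k).
\end{equation}

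Let $\phi_s$ be the probability that $(\tau_{s+1},\tau_{s+2})$ is free at time $s$. Put $j=s+2$, and call $i<j$ \emph{essential} if
\[
\langle z_{\tau_i},z_{\tau_j}\rangle\notin M_{j-1}+\operatorname{span}\{\langle z_{\tau_{i'}},z_{\tau_j}\rangle:i'<j,\ i'\neq i\}.
\]
The index $j-1$ is essential exactly when $(\tau_{s+1},\tau_{s+2})$ is free at time $s$. By exchangeability, every $i<j$ is essential with probability $\phi_s$. The vectors $\langle z_{\tau_i},z_{\tau_j}\rangle$ with $i$ essential are linearly independent modulo $M_{j-1}$. Hence
\[
(s+1)\phi_s\le\E[\dim M_{s+2}-\dim M_{s+1}].
\]
Every element of $M_{k+1}$ is supported on pairs of faces of $K$ that share a vertex, and there are at most $n(Cn^{d-1})^2$ such pairs. Therefore $\sum_{s<k}(s+1)\phi_s=O(n^{2d-1})$. Splitting the sum at $s=n^{d-1/2}$ gives $\sum_{s<k}\phi_s=O(n^{d-1/2})=o(k)$. By \eqref{e:tv},
\begin{equation}\label{e:B}
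\sum_{s<k}\E B_s=o(k).
\end{equation}

\medskip\noindent\emph{Step 3: hits are rare.}
Let
\[
\cS=\{\sigma\in\Sh(K_0):\mu(\sigma)\geq\gamma/|\cT|\}.
\]
Let $h_s(\sigma)\in[0,1]$ be $n^{-2d-2}$ times the number of octahedra $O\subseteq\cS$ that $\sigma$ hits at time $s$. We sum the inequality of Lemma \ref{l:hits} over all octahedra $O\subseteq\cS$. Each face lies in $O(n^{d+1})$ octahedra, and each face of $\cS$ has $\mu$-measure $\Omega(n^{-d-1})$. So
\[
\sum_{s<k}h_s(\tau_{s+1})\le O(n^{d-1})+O(1)\sum_{s<k}\mu\{\sigma':(\tau_{s+1},\sigma')\text{ is free at time }s\}.
\]
Take expectations and apply \eqref{e:tv} to both sides. Together with \eqref{e:B} this gives
\begin{equation}\label{e:h}
\sum_{s<k}\E\int h_s\,d\mu=o(k).
\end{equation}

\medskip\noindent\emph{Step 4: the contradiction.}
Let $\Phi$ be the number of Flores complexes contained in $\cS$. A pair of disjoint faces lies in $O(n^{d+1})$ Flores complexes, and a pair $(\sigma,O_\sigma)$ determines the Flores complex. By Lemma \ref{l:flores} and the definition of $\cS$, for every $s<k$,
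\[
\Phi\le O(n^{3d+3})\Bigl(A_s+B_s+\int h_s\,d\mu\Bigr).
\]
Averaging over $s$ and using \eqref{e:A}, \eqref{e:B} and \eqref{e:h}, we get $\E\Phi=o(n^{3d+3})$. By Theorem \ref{t:ES} and Markov's inequality, for every fixed $\delta>0$ whp $|\cS|\le\delta|\cT|$.

The relative entropy of $\mu$ with respect to the uniform measure on $\cT$ is at least $\mu(\cS)\log(|\cT|/|\cS|)-\log2$, and its expectation is $D_t\le1/\gamma$. So for every fixed $\delta\in(0,1)$,
\[
\E\mu(\cS)\le o(1)+\frac{1/\gamma+\log2}{\log(1/\delta)},
\]
and hence $\E\mu(\cS)=o(1)$. But $\mu(\Sh(K_0)\setminus\cS)\le\gamma$, so
\[
2\gamma\le r_t=\E\mu(\Sh(K_0))\le\gamma+o(1).
\]
This is a contradiction. \qed

\subsection{Skewness: proof of Theorems \ref{main2} and \ref{main3}}\label{s:final}

\begin{corollary}\label{c:skew}
Let $\cH$ be a dense host, $p=O(1/n)$ and $Y=\cH_p$. Then whp every subcomplex $K\subseteq Y$ that embeds in $\R^{2d}$ has $\beta(K;\F_2)=o(n^d)$. Moreover, whp
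\[
\sk(Y)=\df(Y)+o(n^d)=\beta(Y;\R)+o(n^d).
\]
\end{corollary}

\begin{proof}
Choose a constant $C$ with $np\le C/2$. Since $d\geq2$, by Chernoff's bound whp every vertex lies in at most $Cn^{d-1}$ faces of $Y$. Fix $\epsilon>0$. The expected number of subcomplexes of $Y$ with the three properties in Theorem \ref{t:count} is at most
\[
e^{-Cn^d}\sum_m\frac{(p|\cT|)^m}{m!}=e^{-Cn^d+p|\cT|}=o(1).
\]
This proves the first statement.

Deleting a face lowers the Betti number by at most one. So whp
\[
\sk(Y)\geq\beta(Y;\F_2)-o(n^d)\geq\df(Y)-o(n^d).
\]
Conversely, the subcomplex given by Lemma \ref{l:basis} is almost acyclic with $r=0$, so it embeds by Lemma \ref{l:embed}. Thus whp $\sk(Y)\le\df(Y)+o(n^d)$. The last equality is part of Lemma \ref{l:basis}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Combine Corollary \ref{c:skew} for $\cH=\cT$ with Theorem \ref{t:LP}.
\end{proof}

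\begin{proof}[Proof of Theorem \ref{main3}]
Consider the incidence graph between the faces of $Y$ and the ridges of the complete multipartite complex. A ridge that misses class $i$ lies in an asymptotically Poisson number of faces, with mean $c\lambda_i$. In a bounded number of steps of exploration, whp each newly found face brings a new vertex, and explorations from two random roots do not meet. So the incidence graph converges locally, in probability, to the corresponding multi-type Poisson tree.

By Theorem \ref{t:BLS}, $\df(Y)/n^d$ converges in probability to a constant $b(c)$. The function $\df$ is monotone under inclusion, so $b$ is non-decreasing. Let $c^*=\inf\{c:b(c)>0\}$. We have $c^*<\infty$, because for large $c$ the faces outnumber the ridges. We have $c^*>0$ by Theorem \ref{t:LP}, because $Y$ can be coupled as a subcomplex of a Linial--Meshulam complex on the same vertex set. Now (1) follows from Lemmas \ref{l:thin} and \ref{l:embed}, and (2) follows from Corollary \ref{c:skew}.

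If all $\lambda_i=1$, then the local limit is the same as that of $Y_d(n,c/n)$. So the ratio of $\df$ to the number of ridges has the same limit in the two models. By Lemma \ref{l:basis} and Theorem \ref{t:LP}, this limit is $0$ for $c<c_d$ and $b_d(c)$ for $c>c_d$. The multipartite complex has $(d+1)n^d$ ridges, which gives the stated values.
\end{proof}

\section{Discussion}\label{s:dis}
We have located the sharp threshold for embeddability in $\R^{2d}$, and determined the skewness above it. The closest analogue of the genus is a different parameter, the least middle Betti number of a $2d$-manifold that contains the complex (see \cite{PT}). Our method does not determine it. Theorem \ref{t:DEK} suggests the following.

\begin{question}
Let $c>c_d$. Is it true that whp every closed $(d-1)$-connected $2d$-manifold $M$ containing $Y_d(n,c/n)$ satisfies $\dim H_d(M;\F_2)\geq(1-o(1))b_d(c)\binom nd$?
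\end{question}

For $d=2$ our embedding depends on Freedman's theorem and is only topological. The van Kampen obstruction is not complete in this dimension \cite{FKT}, so Theorem \ref{t:SW} is not available.

\begin{question}
Does $Y_2(n,c/n)$ whp have a PL embedding in $\R^4$ for every $c<c_2$?
\end{question}

Theorem \ref{main3} assumes that the vertex classes have comparable sizes. For graphs, Do, Erde and Kang \cite{DEK} showed that the threshold is $(n_1n_2)^{-1/2}$ without this assumption, although the behaviour above it changes. The first step of our argument for non-embeddability is a comparison between all pairs of faces and intersecting pairs, and it is sensitive to small classes.

\begin{question}
What is the threshold for $Y(n_0,\dots,n_d;p)$ to embed in $\R^{2d}$ when the class sizes have different orders of magnitude?
\end{question}

Finally, we do not know how closely the two transitions agree when the faces are added one at a time.

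\begin{question}
In the random $d$-complex process, how many steps separate the first $\F_2$-cycle that is not a sum of boundaries of $(d+1)$-simplices in the complex from the loss of embeddability in $\R^{2d}$?
\end{question}

\end{document}
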